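\documentclass[10pt]{article}
\usepackage{amsthm,amsmath,amssymb}

\def\Z{{\bf Z}}
\def\C{{\bf C}}
\def\F{{\bf F}}
\def\e{\varepsilon}
\def\GG{\mathcal{G}}
\def\EE{\mathcal{E}}
\def\PP{\mathcal{P}}
\def\E{\mathbb{E}}
\def\Pr{\mathbb{P}}
\def\fsl{\mathfrak{sl}}
\def\gap{{\rm gap}}
\def\Tr{{\rm Tr}}

\newtheorem{lem}{Lemma}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{prp}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{thmc}{Theorem C}

\title{Expansion in $SL_d(\Z/q\Z)$, generators arbitrary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\mu$ be a symmetric probability measure on $SL_d(\Z/q\Z)$, and let
$\beta$ be the least mass that it puts outside a proper subgroup.
We show that if $q$ avoids a set of density $O(\exp(-\e^{-a}))$, then the
spectral gap of every such $\mu$ lies between $\e\beta$ and $2\beta$.
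In particular, for these moduli all connected Cayley graphs, of any degree,
have expansion constant at least $\e/2$.
Passing from $q$ to $q^j$ costs only a power of $j$, and for an arbitrary
modulus the loss is at most a power of its logarithm.
\end{abstract}

\section{Introduction}

The expansion constant $c(\GG)$ of a finite graph $\GG$ is the minimum of
$|\partial X|/|X|$ over nonempty sets $X$ containing at most half of the
vertices, where $\partial X$ is the set of edges leaving $X$.
Graphs whose expansion constants stay away from zero are called expanders.
We write $\GG(K,S)$ for the Cayley graph of a group $K$ with respect to a
symmetric generating set $S$.
Fix $d\ge2$, put $G_q=SL_d(\Z/q\Z)$, and let $\pi_q$ denote reduction modulo $q$.

Bourgain and Varj\'u \cite{BV} proved that if a finite symmetric set
$S\subset SL_d(\Z)$ generates a Zariski dense group, then the Cayley graphs
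of its reductions modulo all integers $q$ are expanders.
Their lower bound depends on $S$, and they raised the problem of
allowing arbitrary generators of $G_q$.
We solve this problem for a proportion of the moduli as close to 1 as
we wish, with no restriction on the number of generators.
For these moduli we determine the spectral gap of every symmetric random walk
up to a constant factor.

Let $\mu$ be a symmetric probability measure on a finite group $K$.
Denote by $1-\gap(\mu)$ the largest eigenvalue of convolution by $\mu$ on
functions of mean zero, and put
\[
\beta(\mu)=\min\{\mu(K\setminus H): H\text{ is a proper subgroup of }K\}.
\]
Testing on the indicator function of $H$ shows that $\gap(\mu)\le2\beta(\mu)$.
For $q\ge2$, let $\kappa(q)$ be the largest number such that
\[
\kappa(q)\beta(\mu)\le\gap(\mu)\le2\beta(\mu)
\]
for all symmetric probability measures $\mu$ on $G_q$.
Our main result is

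\begin{thm}
\label{th_main}
There are $a,C>0$ depending only on $d$ such that the following hold.
\begin{itemize}
\item[(i)] For any $0<\e<1$ and $X\ge2$, all but at most $C\exp(-\e^{-a})X$
integers $2\le q\le X$ satisfy
\[
\kappa(q^j)\ge\e j^{-C}\quad\text{for every }j\ge1.
\]
\item[(ii)] Every $q\ge2$ satisfies $\kappa(q)\ge C^{-1}(\log 2q)^{-C}$.
\end{itemize}
\end{thm}

\begin{cor}
\label{cr_main}
For any $\delta>0$ there are $\e>0$ and a set $\mathcal Q$ of integers of
lower density at least $1-\delta$ such that
\[
c(\GG(G_{q^j},S))\ge\e j^{-C}
\]
for all $q\in\mathcal Q$, all $j\ge1$ and all symmetric generating sets
$S$ of $G_{q^j}$.
\end{cor}

In particular, along $\mathcal Q$ the expansion constant in the theorem of
\cite{BV} can be taken independent of $S$, as long as $\pi_q(S)$ generates $G_q$.

The statement one would like to have is $\inf_q\kappa(q)>0$.
We do not prove it, and for fixed $S$ and exceptional $q$ our results do not
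replace \cite{BV}.
On the other hand, a single $\e$ cannot work in (i) on a set of density one
unless the full statement is true.
Indeed, such a set contains a multiple $q$ of any given $q_0$, and lifting
measures uniformly along the fibres of $G_q\to G_{q_0}$ shows that
$\kappa(q_0)\ge\kappa(q)/2$.

For a fixed set of generators, expansion is known for other
algebraic groups as well; see Salehi Golsefidy and Varj\'u \cite{SV},
He and de Saxc\'e \cite{HS}, and Tang and Zhang \cite{TZ}.
The question of uniformity in the generators goes back to Lubotzky and
Weiss \cite{LW}.
Breuillard and Gamburd \cite{BrG} settled it for $SL_2(\F_p)$ outside a
sparse set of primes.
The work closest to ours is that of Becker and Breuillard \cite{BB2}, who
extended this to groups of Lie type of bounded rank over $\F_{p^k}$, with $k$
bounded and at most $X^\delta$ exceptional primes up to $X$.
Those two papers concern fields, so they cover a set of moduli of density zero.
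Polylogarithmic bounds modulo powers of a fixed prime are due to Gamburd and
Shahshahani \cite{GS}, Dinai \cite{Din} and Bradford \cite{Bra}.

We rely on three results from the literature.
For a tuple $g=(g_1,\ldots,g_k)$ in a group, let $\sigma_g$ be the average
of the $2k+1$ point masses at $1,g_1^{\pm1},\ldots,g_k^{\pm1}$.
We write $\nu^{(n)}$ for the $n$-fold convolution of $\nu$.
The first result is a special case of \cite[Theorem 1.3]{BB1}, where an
algebraic analogue of $\beta(\mu)$ also appears.

\begin{thma}[Becker, Breuillard]
Given $d,k,D$ there are $c,C>0$ with the following property.
If $g\in SL_d(\C)^k$ generates a Zariski dense subgroup, and $f$ is a
polynomial of degree at most $D$ that does not vanish identically on $SL_d$, then
$\sigma_g^{(n)}(\{f=0\})\le Ce^{-cn}$ for all $n$.
\end{thma}

The second rests on the product theorems of \cite{Hel}, \cite{BGT} and \cite{PS}.
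Part (a) is their standard consequence.
For part (b) see \cite{Var} and \cite[Proposition 8]{SV}.

\begin{thmb}[Helfgott; Breuillard, Green, Tao; Pyber, Szab\'o; Varj\'u]
\leavevmode
\begin{itemize}
\item[(a)] For $p$ prime, each connected Cayley graph of $G_p$ has diameter at
most $C(\log 2p)^C$, where $C=C(d)$.
\item[(b)] For any $\e>0$ there are $\delta,C>0$ depending on $\e$ and $d$ with
the following property. Let $r$ be square-free and let $\nu$ be a probability
measure on $G_r$. If $\|\nu\|_2>|G_r|^{-1/2+\e}$, and $\nu(xH)<[G_r:H]^{-\e}$
for all $x\in G_r$ and all proper subgroups $H$, then
$\|\nu*\nu\|_2\le C\|\nu\|_2^{1+\delta}$.
\end{itemize}
\end{thmb}

The third is the arithmetic Nullstellensatz \cite[Theorem 1]{KPS}.

\begin{thmc}[Krick, Pardo, Sombra]
Suppose that $F_1,\ldots,F_s\in\Z[x_1,\ldots,x_m]$ have no common complex zero,
degrees at most $D$, and coefficients bounded by $e^h$.
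Then the ideal they generate contains an integer $R\ge1$ with
$\log R\le C(m)D^m(h+\log s+D)$.
\end{thmc}

\section{Notation and outline of the proof}

The letters $c,C$ denote positive constants that may change from line to line.
Unless stated otherwise, they and the constants implied by $\ll$ depend only on $d$.
All representations are unitary.
If $\rho$ is a representation of $K$ and $\mu$ is symmetric, we put
\[
\EE_\mu(v)=\langle v-\rho(\mu)v,v\rangle
=\frac12\sum_{s\in K}\mu(s)\|\rho(s)v-v\|^2 .
\]
Let $\gap(\mu;\rho)$ be the minimum of $\EE_\mu$ over unit vectors.
Then $\gap(\mu)$ is the minimum of $\gap(\mu;\rho)$ over nontrivial
irreducible $\rho$.
The {\em level} of a representation of $G_q$ is the least $\ell|q$ such that it
factors through $G_\ell$.
Note that $\beta$ does not decrease when $\mu$ is pushed to a nontrivial quotient.

The theorem follows from three propositions.
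The first gives a constant depending only on $d$ at all levels outside a
sparse set, and this set is the same for all measures.

\begin{prp}
\label{pr_level}
There are $b,c>0$ and a set $E$ of positive integers with
$|E\cap[1,X]|\ll X^{1-b}$ such that
\[
\gap(\mu;\rho)\ge c\beta(\mu)
\]
for every $q$, every symmetric probability measure $\mu$ on $G_q$, and every
nontrivial irreducible representation $\rho$ whose level is not in $E$.
\end{prp}

\begin{prp}
\label{pr_polylog}
Every square-free $r\ge2$ satisfies $\kappa(r)\ge c(\log 2r)^{-C}$.
\end{prp}

\begin{prp}
\label{pr_power}
If $q\ge2$ and $q\,|\,Q\,|\,q^j$, then $\kappa(Q)\ge j^{-C}\kappa(q)$.
\end{prp}

\begin{proof}[Proof of Theorem \ref{th_main}]
If $r$ is the product of the primes dividing $q$, then $q|r^j$ for some
$j\le\log_2q$.
So (ii) follows from Propositions \ref{pr_polylog} and \ref{pr_power}.

Let $Y(q)$ be the largest divisor of $q$ in $E\cup\{1\}$.
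Use Proposition \ref{pr_level} for the levels outside $E$, and apply (ii) to
$G_\ell$ for the levels $\ell\in E$.
This gives
\[
\kappa(q)\ge c(\log 3Y(q))^{-C}.
\]
The number of $q\le X$ with $Y(q)>Y$ is at most
$X\sum_{\ell\in E,\,\ell>Y}\ell^{-1}\ll XY^{-b}$.
Hence the number of $q\le X$ with $\kappa(q)<\e$ is $\ll X\exp(-\e^{-a})$ for
some $a>0$.
Now apply Proposition \ref{pr_power} with $Q=q^j$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cr_main}]
Let $\mu$ be uniform on a symmetric generating set $S$ of $G_Q$.
Then $\beta(\mu)\ge1/|S|$.
If $|X|\le|G_Q|/2$, then in $l^2(G_Q)$ we have
$|\partial X|/|S|=\EE_\mu(1_X)\ge\gap(\mu)|X|/2$.
Thus $c(\GG(G_Q,S))\ge\kappa(Q)/2$.
\end{proof}

Proposition \ref{pr_level} is proved by the method of Sarnak and Xue \cite{SX}
and Bourgain and Gamburd \cite{BG}.
It requires that the walk escapes from subgroups modulo most square-free
integers, whatever the generators.
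We prove this in Section \ref{sc_small} for tuples of bounded length.
As in \cite{BrG} and \cite{BB2}, we transfer information from characteristic
zero: bad moduli divide certain integers given by the Nullstellensatz, and
these integers have few small divisors.
Proposition \ref{pr_power} is proved in Section \ref{sc_large} by a direct
argument about abelian extensions, which needs no product theorem.

The next lemma reduces arbitrary measures to tuples.
We run the walk for time $1/\beta(\mu)$ and sample from the resulting measure.

\begin{lem}
\label{lm_heat}
Let $\mu$ be a symmetric probability measure on a finite group $K$ with
$\beta=\beta(\mu)>0$.
There is a symmetric probability measure $\nu$ such that $\nu(H)\le3/5$ for all
proper subgroups $H$, and $\EE_\nu(v)\le\beta^{-1}\EE_\mu(v)$ in every
representation.
\end{lem}
\begin{proof}
Let $\nu_t=e^{-t}\sum_{n\ge0}t^n\mu^{(n)}/n!$ and $\nu=\nu_{1/\beta}$.
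The second claim follows from the spectral theorem, since $1-e^{-tx}\le tx$.
For the first, put $m=\mu(K\setminus H)\ge\beta$ and $P(t)=\nu_t(H)$.
By the symmetry of $\mu$,
\[
P'(t)=-mP(t)+\sum_{xH\ne H}\mu(xH)\nu_t(xH)\le m(1-2P(t)).
\]
So $P(t)\le(1+e^{-2mt})/2$, and $P(1/\beta)\le(1+e^{-2})/2<3/5$.
\end{proof}

\section{Square-free moduli}
\label{sc_small}

In this section we prove Proposition \ref{pr_polylog} and the following
statement. Here $p_0=p_0(d)$ is a large constant.

\begin{prp}
\label{pr_flat}
Let $k\ge1$ and $\eta>0$.
There are $0<\alpha<1/2$, $C>0$ and a set $E_0$ of square-free integers greater
than $1$, all depending only on $d,k,\eta$, with the following properties.
The set $E_0$ contains the primes $p\le p_0$, and
$\sum_{u\in E_0}u^{\alpha-1}<\infty$.
If $r\ge C$ is square-free with no divisor in $E_0$, and $g\in G_r^k$ generates
$G_p$ modulo each prime $p|r$, then
\[
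\|\sigma_g^{(n)}\|_2\le|G_r|^{-1/2+\eta}\quad\text{for some }n\le C\log r.
\]
\end{prp}

We begin with standard facts about subgroups.
Let $D=\max(d,J)$, where $J$ is the constant in Jordan's theorem for $GL_d$.
For a field $F$, let $\PP_F$ be the space of regular functions on $SL_d$ over $F$
given by polynomials of degree at most $D$.
This space is invariant under translations.
For every $F$, the monomials $f_1,\ldots,f_N$ of degree at most $D$ that are not
divisible by $x_{11}\cdots x_{dd}$ form a basis of it.
We call a subset of $SL_d(F)$ {\em degenerate} if some nonzero $f\in\PP_F$
vanishes on it.

\begin{lem}
\label{lm_deg}
A subgroup of $SL_d(\C)$ that is not Zariski dense is degenerate.
For $p>p_0$, a subgroup of $G_p$ is degenerate if and only if it is proper.
\end{lem}
\begin{proof}
A subgroup $H$ is degenerate in each of two cases.
First, suppose that it has an abelian subgroup of index at most $J$.
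This subgroup spans a commutative algebra, so it lies in a hyperplane.
Hence a product of at most $J$ nonzero linear forms vanishes on $H$.
Second, suppose that $H$ normalizes a nonzero proper subspace
$\mathfrak h\subset\fsl_d$.
Take $0\ne Z\in\mathfrak h$ and a linear form $\varphi\ne0$ on $\fsl_d$ that
kills $\mathfrak h$.
Then $x\mapsto\varphi(xZx^{-1})$ has degree at most $d$ and vanishes on $H$.
It is nonzero because the adjoint representation is irreducible.

Over $\C$, finite groups fall under the first case.
Infinite groups that are not dense fall under the second, with $\mathfrak h$ the
Lie algebra of the Zariski closure.
A subgroup of $G_p$ of order prime to $p$ lifts to characteristic zero, so it
falls under the first case.
If $p$ divides $|H|$, let $\mathfrak h$ be the span of the logarithms of the
elements of order $p$ in $H$.
By Nori \cite[Theorem B]{Nor}, $\mathfrak h=\fsl_d$ implies $H=G_p$ for large $p$.
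So the second case applies when $H$ is proper.

Finally, restrict a nonzero $f\in\PP_{\F_p}$ to the open Bruhat cell and clear
denominators.
We get a nonzero polynomial of bounded degree in $d^2-1$ variables.
For large $p$ it is nonzero at some point of the cell over $\F_p$, so $G_p$ is
not degenerate.
\end{proof}

For an $N$-tuple $\omega=(w_1,\ldots,w_N)$ of words in $k$ letters, put
\[
\Delta_\omega(g)=\det\big(f_i(w_j(g))\big)_{i,j\le N}.
\]
Writing inverses as adjugates, we regard $\Delta_\omega$ as an integer polynomial
in the $kd^2$ entries of $g$.
Over a field, it vanishes exactly when $\{w_1(g),\ldots,w_N(g)\}$ is degenerate.
Let $\Omega_0$ be the finite set of $N$-tuples of words of length at most $N$.
Then
\begin{equation}
\label{eq_ball}
\langle g\rangle\text{ is not degenerate}\iff
\Delta_{\omega}(g)\ne0\text{ for some }\omega\in\Omega_0.
\end{equation}
To see this, let $I_n\subset\PP_F$ consist of the functions that vanish on the
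ball of radius $n$ in $\langle g\rangle$.
We have $f\in I_{n+1}$ if and only if $f(s\,\cdot)\in I_n$ for all
$s\in\{1,g_i^{\pm1}\}$.
So the decreasing sequence $I_n$ is constant once two consecutive terms agree,
and in particular from $n=N$ on.

\begin{lem}
\label{lm_index}
Let $r$ be square-free with all prime factors greater than $p_0$, and let $H<G_r$.
Let $u$ be the product of the primes $p|r$ with $\pi_p(H)\ne G_p$.
Then $[G_r:H]\le u^{d^2}$.
\end{lem}
\begin{proof}
It is enough to show that $\pi_p(H)=G_p$ implies that $H$ contains the factor $G_p$.
If it does not, the normal subgroup $H\cap G_p$ of $G_p$ is central, and
$PSL_d(\F_p)$ is a quotient of $\pi_{r/p}(H)$.
It is then a quotient of a subgroup $L<G_{p'}$ for some prime $p'\ne p$.

A Sylow $p$-subgroup $P$ of $L$ is diagonalizable over $\overline\F_{p'}$, as $p>d$.
Its normalizer permutes its eigencharacters, so it induces at most $d!$
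automorphisms of $P$.
By the Frattini argument, the same bound holds in each quotient of $L$.
But in $PSL_d(\F_p)$ the diagonal matrices induce at least $(p-1)/2$
automorphisms of the upper unitriangular group.
This is a contradiction for large $p$.
\end{proof}

Let $\omega$ now consist of $N$ independent random words.
Each is a product of $n$ factors, chosen independently and uniformly from the
identity, the $k$ letters and their inverses.
We denote the law of $\omega$ by $\Pr_n$.
Let $r>1$ be square-free with all prime factors greater than $p_0$.
We say that $r$ is {\em $\gamma$-exceptional} if some $g\in G_r^k$ generates
$G_p$ modulo each $p|r$ and satisfies
\[
\Pr_n\big(\Delta_\omega(g)\equiv0\bmod r\big)\ge r^{-\gamma},
\qquad n=\lceil\log r\rceil .
\]

\begin{lem}
\label{lm_count}
There are $\gamma>0$ and $A\ge1$ depending on $d,k$ such that the number of
$\gamma$-exceptional $r$ with $\lceil\log r\rceil=n$ is $\ll_k e^{n(1-1/4A)}$.
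\end{lem}

The idea of lowering the dimension one random word at a time is also used in
the study of random groups; see \cite{BGl}.

\begin{proof}
In this proof constants may depend on $k$, and $n$ is large.
Let $U\subset SL_d(\C)^k$ be the set of tuples that generate a Zariski dense
subgroup.
For $h\in U$ we have
\begin{equation}
\label{eq_char0}
\Pr_n(\Delta_\omega(h)=0)\le Ce^{-c_1n}.
\end{equation}
Indeed, reveal the columns of the determinant one by one.
Given $w_1,\ldots,w_{j-1}$, choose a nonzero $f\in\PP_\C$ that vanishes at
$w_1(h),\ldots,w_{j-1}(h)$.
If column $j$ lies in the span of the earlier ones, then $f(w_j(h))=0$, and
Theorem A bounds the probability of this.

Put $t=kd^2$, and let $\omega_1,\ldots,\omega_t$ be independent with law $\Pr_n$.
Call this system {\em inconsistent} if
$\Delta_{\omega_1},\ldots,\Delta_{\omega_t}$ have no common zero in $U$.
In that case, for each $\omega_0\in\Omega_0$ the polynomials
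\[
\det g_i-1\ \ (i\le k),\qquad \Delta_{\omega_j}(g)\ \ (1\le j\le t),\qquad
1-y\Delta_{\omega_0}(g)
\]
in the variables $g,y$ have no common complex zero, by (\ref{eq_ball}) and
Lemma \ref{lm_deg}.
Their degrees are at most $Cn$ and their coefficients are bounded by $e^{Cn}$.
Let $R$ be the product over $\omega_0\in\Omega_0$ of the integers given by
Theorem C.
It depends only on the system, and $\log R\le n^A$ for some $A=A(d,k)\ge1$.
We set $\gamma=\min(c_1/2,1/8At)$.

Let $r$ be $\gamma$-exceptional with $\lceil\log r\rceil=n$, and fix a tuple $g$
as in the definition.
Let $B_r$ be the event that $\Delta_{\omega_j}(g)\equiv0\bmod r$ for $1\le j\le t$.
Its probability is at least $e^{-\gamma nt}$.
If $B_r$ occurs and the system is inconsistent, then $r|R$.
Indeed, for each $p|r$, (\ref{eq_ball}) and Lemma \ref{lm_deg} give
$\omega_0\in\Omega_0$ with $\Delta_{\omega_0}(g)\not\equiv0\bmod p$.
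The corresponding polynomials then have a common zero modulo $p$.

We claim that, conditionally on $B_r$, the system is inconsistent with
probability at least $1/2$.
Under this conditioning the $\omega_j$ are still independent, and the law of
each is at most $e^{\gamma n}\Pr_n$.
Let $V_j\subset SL_d(\C)^k$ be the set of common zeros of
$\Delta_{\omega_1},\ldots,\Delta_{\omega_j}$.
By B\'ezout's inequality it has at most $(Cn)^t$ irreducible components.
Choose a point of $U$ on each component that meets $U$.
By (\ref{eq_char0}), the conditional probability that $\Delta_{\omega_{j+1}}$
vanishes at one of these points is $\ll n^te^{-c_1n/2}$.
If it vanishes at none, then the largest dimension of a component meeting $U$
drops when we pass to $V_{j+1}$.
Since $\dim V_0<t$, the claim follows.

It remains to count divisors.
The integer $R$ has at most $2n^A$ prime factors.
With $s=1-1/2A$, the number of square-free $r\le e^n$ that divide $R$ is at most
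\[
e^{ns}\prod_{p|R}(1+p^{-s})\le\exp\Big(ns+\sum_{i\le2n^A}i^{-s}\Big)
\le\exp(ns+C\sqrt n).
\]
For each exceptional $r$, with probability at least $e^{-\gamma nt}/2$ the system
is inconsistent and $r$ is one of these divisors.
Taking expectations, we find that there are at most
$2\exp(\gamma nt+ns+C\sqrt n)$ exceptional $r$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr_flat}]
Let $E_0$ consist of the primes $p\le p_0$ and the $\gamma$-exceptional integers.
By Lemma \ref{lm_count}, we may take $\alpha=1/5A$.

Let $H$ be a proper subgroup of $G_r$, and let $u>1$ be as in Lemma \ref{lm_index}.
If $w_1(g),\ldots,w_N(g)$ all lie in $xH$, then they form a degenerate set modulo
each $p|u$, so $\Delta_\omega(g)\equiv0\bmod u$.
As $u\notin E_0$, we get
\[
\sigma_g^{(n)}(xH)<u^{-\gamma/N}\le[G_r:H]^{-\e},
\qquad \e=\min(\eta,\gamma/Nd^2),
\]
for $n=\lceil\log u\rceil$.
The maximum of the left hand side over $x$ does not increase with $n$.
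So the inequality holds for all $x$, all proper $H$ and all
$n\ge n_0=\lceil\log r\rceil$.

Taking $H=\{1\}$ gives $\|\sigma_g^{(n)}\|_2\le|G_r|^{-\e/2}$ for $n\ge n_0$.
Let $\delta$ be given by Theorem B(b), and let $r$ be large.
As long as $\|\sigma_g^{(n)}\|_2>|G_r|^{-1/2+\e}$, doubling $n$ divides this norm by
at least $|G_r|^{\e\delta/4}$.
Starting from $n_0$, this can happen at most $2/\e\delta$ times.
\end{proof}

The commutator argument in the next proof follows Babai and Seress \cite{BS}.

\begin{proof}[Proof of Proposition \ref{pr_polylog}]
We first show that every connected Cayley graph of $G_r$ has diameter at most
some $\Lambda\ll(\log2r)^C$.
Write $G_r$ as a product of $m\ll\log 2r$ blocks: one for each prime $p|r$ with
$p>p_0$, and one for all the remaining primes together.
By Theorem B(a), the connected Cayley graphs of the blocks have diameter at most
some $1\le T\ll(\log2r)^C$.

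Fix $p|r$ with $p>p_0$, and let $B$ be a block other than $G_p$.
By Schreier's lemma, the kernel of $G_r\to B$ is generated by elements of length at
most $2T+1$.
One of them, say $h$, is not central modulo $p$.
The conjugates of $h^{\pm1}$ by words of length at most $T$ generate $G_p$ modulo $p$.
So each element of $G_p$ has a lift of length at most $5T^2$ that is trivial in $B$.

Each element of $G_p$ is a product of two commutators \cite{Tho}.
Suppose that all elements of $G_p$ have lifts of length at most $L$ that are
trivial in one family of blocks, and that the same holds for a second family.
Taking commutators gives lifts of length at most $8L$ that are trivial in both.
After $\lceil\log_2m\rceil$ rounds we see that the elements of the factor $G_p$
have length $\ll m^3T^2$.
Hence the diameter is $\ll m^4T^2$.

Now let $\beta(\mu)>0$, and take $\nu$ from Lemma \ref{lm_heat}.
Let $g_1,g_2,\ldots$ be independent with law $\nu$.
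Until they generate $G_r$, each new element enlarges the generated subgroup with
conditional probability at least $2/5$.
So the first $k=\lceil5\log_2|G_r|\rceil$ of them generate with probability at
least $1/2$.
When they do, a unit vector $v$ in a nontrivial irreducible representation $\rho$
satisfies
\[
2=\E_{x\in G_r}\|\rho(x)v-v\|^2\le\Lambda^2\sum_{i\le k}\|\rho(g_i)v-v\|^2 .
\]
Taking expectations gives
$1\le2k\Lambda^2\EE_\nu(v)\le2k\Lambda^2\beta(\mu)^{-1}\EE_\mu(v)$.
\end{proof}

\section{Moduli with large exponents}
\label{sc_large}

In this section we prove Proposition \ref{pr_power}.
Spectral gaps of abelian extensions of quasirandom groups were studied by
Lindenstrauss and Varj\'u \cite{LV} and by Salehi Golsefidy and Srinivas \cite{SS}.
Our quotients have representations of small dimension, so we need a statement that
assumes no quasirandomness.
Its proof uses the Fourier analysis of the linearity test, as in \cite{BCHKS}.

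\begin{lem}
\label{lm_ext}
For each $L\ge1$ there is $c_L>0$ with the following property.
Let $M$ be a proper abelian normal subgroup of a finite group $K$.
Assume that for each nontrivial character $\xi\in\widehat M$ there is a nontrivial
$K$-invariant subgroup $W\subset\widehat M$, each element of which is a product of at
most $L$ conjugates of $\xi^{\pm1}$.
Let $\mu$ be a symmetric probability measure on $K$, and let $\bar\mu$ be its image in
$K/M$. Then
\[
\gap(\mu)\ge c_L\min\big(\gap(\bar\mu),\beta(\mu)\big).
\]
\end{lem}
\begin{proof}
Put $\lambda=\gap(\bar\mu)$ and $\e=\gap(\mu)$.
We may assume that $\e<\theta\lambda$, where $\theta$ is small in terms of $L$.
We will find a proper subgroup $H$ with $\mu(K\setminus H)\le500L^2\e$.
Below, $o(1)$ denotes a quantity that tends to $0$ with $\theta$, at a rate depending
only on $L$.

We work in $L^2(K)$ with the uniform probability measure, and we write $\EE$ for
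$\EE_\mu$ in the left regular representation.
This space is the orthogonal sum of the left invariant subspaces
\[
V_\chi=\{f: f(xm)=\chi(m)f(x)\text{ for }x\in K,\ m\in M\},\qquad\chi\in\widehat M.
\]
For $f\in V_1$ we have
\begin{equation}
\label{eq_poincare}
\|f-\E f\|^2\le\lambda^{-1}\EE(f).
\end{equation}
Put $f^*=f/\max(1,|f|)$.
This operation preserves each $V_\chi$.
It does not increase $\EE$, since the projection of $\C$ onto the unit disc is
1-Lipschitz.
If $f\in V_\chi$ is a unit vector with $\EE(f)=o(1)\lambda$, then
(\ref{eq_poincare}) applied to $|f|$ gives
\begin{equation}
\label{eq_modulus}
\big\||f|-1\big\|=o(1),\qquad\text{hence}\qquad\|f-f^*\|=o(1).
\end{equation}
For functions bounded by 1 we also have
\begin{equation}
\label{eq_leibniz}
\EE(ff')^{1/2}\le\EE(f)^{1/2}+\EE(f')^{1/2}.
\end{equation}
Suppose that $f,f'\in V_\chi$ are unit vectors and that $\EE(f)$ and $\EE(f')$ are
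$o(1)\lambda$.
Then $f^*\overline{f'^*}\in V_1$ has norm $1-o(1)$.
By (\ref{eq_poincare}) and (\ref{eq_leibniz}), it is within $o(1)$ of its mean.
Therefore
\begin{equation}
\label{eq_unique}
|\langle f,f'\rangle|=1-o(1).
\end{equation}

Since $\e<\lambda$, there are $\xi\ne1$ and a unit vector $f\in V_\xi$ with $\EE(f)=\e$.
Let $W$ be the subgroup associated with $\xi$, and let $\chi\in W$.
A suitable product of at most $L$ right translates of $f^*$ and $\overline{f^*}$
lies in $V_\chi$.
It has norm $1-o(1)$, and its value of $\EE$ is at most $L^2\e$.
So the least eigenvalue of $\EE$ on $V_\chi$ is at most $2L^2\e$.
By (\ref{eq_unique}) this eigenvalue is simple.
Let $f_\chi$ be a corresponding unit eigenvector.

Right translations preserve $\EE$ and permute the spaces $V_\chi$, $\chi\in W$.
So they permute the lines $\C f_\chi$, and we can define a function $\psi$ on $K$ by
\[
\psi(xy^{-1})=\E_{\chi\in W}f_\chi(x)\overline{f_\chi(y)}.
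\]
Taking $x=y$ or $x=sy$ and averaging over $y$, we obtain
\begin{equation}
\label{eq_psi}
\psi(1)=1,\qquad\sum_s\mu(s)\psi(s)\ge1-2L^2\e.
\end{equation}
Thus $\psi(xy^{-1})$ is the inner product of two unit vectors in $L^2(W)$.
The angle between complex lines is a metric, so $\tau(z)=\arccos|\psi(z)|$
satisfies $\tau(z^{-1})=\tau(z)$ and $\tau(zz')\le\tau(z)+\tau(z')$.

Let $M_0\ne M$ be the common kernel of the characters in $W$.
For $m\in M$ we have
$\psi(m)=\E_y\E_\chi\,\chi(y^{-1}my)|f_\chi(y)|^2$.
By (\ref{eq_modulus}) and the invariance of $W$,
\begin{equation}
\label{eq_onM}
\tau=0\text{ on }M_0,\qquad\tau=\pi/2-o(1)\text{ on }M\setminus M_0 .
\end{equation}

We claim that the set $A=\{z:\tau(z)\le1/10\}$ meets more than half of the cosets
of $M$.
For $x,y\in K$ define $\varphi_{x,y}(\chi)=f^*_\chi(x)\overline{f^*_\chi(y)}$ on $W$.
Apply (\ref{eq_unique}) in $V_{\chi\chi'}$ to $f_{\chi\chi'}$ and the normalization of
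$f_\chi^*f_{\chi'}^*$. We get
\[
\E_{x,y}\E_{\chi,\chi'}\,\varphi_{x,y}(\chi)\varphi_{x,y}(\chi')
\overline{\varphi_{x,y}(\chi\chi')}
=\E_{\chi,\chi'}|\langle f^*_\chi f^*_{\chi'},f^*_{\chi\chi'}\rangle|^2=1-o(1).
\]
For $m\in M/M_0$ put $\widehat\varphi_{x,y}(m)=\E_\chi\varphi_{x,y}(\chi)\chi(m)$.
The average over $\chi,\chi'$ on the left equals
$\sum_m|\widehat\varphi_{x,y}(m)|^2\widehat\varphi_{x,y}(m)$.
By Parseval's identity, its modulus is at most $\max_m|\widehat\varphi_{x,y}(m)|$.
Moreover, for all $m\in M$,
\[
|\widehat\varphi_{x,y}(m)-\psi(xmy^{-1})|\le
\E_\chi\big|f^*_\chi(x)\overline{f^*_\chi(y)}-f_\chi(x)\overline{f_\chi(y)}\big|.
\]
The right hand side does not depend on $m$, and its mean over $x,y$ is $o(1)$.
Hence $\E_{x,y}\max_{m\in M}|\psi(xmy^{-1})|=1-o(1)$.
As $|\psi|\le1$ and $xMy^{-1}$ is a uniformly distributed coset, the claim follows.

By the claim, the product set $H=AA$ meets every coset of $M$.
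Given $h_1,h_2\in H$, choose $h_3\in H$ with $m=h_3^{-1}h_1h_2\in M$.
Then $\tau(m)\le6/10$, so $m\in M_0$ by (\ref{eq_onM}).
Since $AM_0=A$, we get $h_1h_2=h_3m\in H$.
Thus $H$ is a subgroup.
It is proper, because $H\cap M\subset M_0$.
Finally, (\ref{eq_psi}) gives
\[
\mu(K\setminus H)\le\mu(K\setminus A)\le\frac{2L^2\e}{1-\cos(1/10)}\le500L^2\e.
\qedhere
\]
\end{proof}

\begin{lem}
\label{lm_cover}
Let $q_1|q_2|q_1^2$ with $q_1\ge2$.
The kernel $M$ of $G_{q_2}\to G_{q_1}$ satisfies the hypothesis of
Lemma \ref{lm_ext} with $L=4d^2$.
\end{lem}
\begin{proof}
Put $s=q_2/q_1$.
The map $x\mapsto(x-1)/q_1$ identifies $M$ with the additive group $\fsl_d(\Z/s\Z)$.
The trace pairing identifies $\widehat M$ with the $d\times d$ matrices over $\Z/s\Z$
modulo scalars.
Both identifications respect conjugation.
We write $\widehat M$ additively, and we let $0\ne\xi\in\widehat M$.

If $2\xi=0$, the conjugates of $\xi$ span a vector space $W$ over $\F_2$ of dimension
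less than $d^2$.
They contain a basis of $W$, and we are done.

Suppose that $2\xi\ne0$.
After a conjugation we may assume that $b=2\xi_{21}\ne0$.
Indeed, if $2\xi$ is diagonal, then two of its diagonal entries differ, and conjugating
by an elementary matrix creates a nonzero entry off the diagonal.
A signed permutation moves such an entry to the position $(2,1)$.
Let $E_{ij}$ be the matrix units, and put
\[
\xi(t)=(1+tE_{12})\xi(1-tE_{12})=\xi+t[E_{12},\xi]-t^2\xi_{21}E_{12}.
\]
Then $\xi(t)+\xi(1)-\xi(t+1)-\xi(0)=tbE_{12}$.
So each multiple of $bE_{12}$ is a sum of four conjugates of $\pm\xi$.
The matrices $E_{ij}$ with $i\ne j$, together with
\[
(1+E_{i+1,i})E_{i,i+1}(1-E_{i+1,i})=E_{i,i+1}-E_{i+1,i}-E_{ii}+E_{i+1,i+1},
\]
form a basis of $\fsl_d(\Z)$ that consists of conjugates of $\pm E_{12}$.
Hence we can take for $W$ the image of $b\,\fsl_d(\Z/s\Z)$ in $\widehat M$.
It is nonzero because $bE_{12}$ is not scalar.
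\end{proof}

\begin{proof}[Proof of Proposition \ref{pr_power}]
We may assume that $j\ge2$.
Put $q_i=\gcd(Q,q^{2^i})$.
Then $q_0=q$, $q_i|q_{i+1}|q_i^2$, and $q_i=Q$ for $i=\lceil\log_2j\rceil$.
Lemmas \ref{lm_ext} and \ref{lm_cover} give
\[
\kappa(q_{i+1})\ge c\min(\kappa(q_i),1)\ge c\kappa(q_i)/2,
\]
and the proposition follows by iteration.
\end{proof}

\section{Proof of Proposition \ref{pr_level}}

Put $\eta=1/32d^2$ and $k=\lceil5N/\eta\rceil$, where $N=\dim\PP_F$ as before.
Let $E_0$ and $\alpha$ be given by Proposition \ref{pr_flat}.
We call an integer {\em good} if it is square-free and has no divisor in $E_0$.
Let $\ell_0$ be a large constant.
We define $E$ to consist of all $\ell\le\ell_0$, and of all $\ell$ that have no
factorization
\begin{equation}
\label{eq_factor}
\ell=ru,\qquad r\text{ good},\qquad\gcd(r,u)=1,\qquad u\le\ell^\eta.
\end{equation}

We first bound the size of $E$.
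Given $\ell$, let $u_1$ be the product of the prime powers $p^m\|\ell$ with $m\ge2$.
Let $u_2$ be the product of a maximal family of pairwise coprime elements of $E_0$
that divide $\ell/u_1$.
Then $\ell/u_1u_2$ is good and prime to $u_1u_2$.
So $u_1u_2>\ell^\eta$ if $\ell\in E$ and $\ell>\ell_0$.
The set $\mathcal U$ of all possible products $u_1u_2$ satisfies
\[
\sum_{u\in\mathcal U}u^{\alpha-1}\le
\prod_p\Big(1+\sum_{m\ge2}p^{m(\alpha-1)}\Big)\prod_{u\in E_0}(1+u^{\alpha-1})<\infty,
\]
because $\alpha<1/2$.
Hence for $X\ge\ell_0$,
\[
|E\cap(X,2X]|\le\sum_{u\in\mathcal U,\ u>X^\eta}\frac{2X}u\ll X^{1-\alpha\eta}.
\]
This gives the required bound with $b=\alpha\eta$.

Now let $\rho$ be irreducible of level $\ell\notin E$, and write $\ell=ru$ as in
(\ref{eq_factor}).
We may assume that $q=\ell$ and $\beta(\mu)>0$.
Take $\nu$ from Lemma \ref{lm_heat}, and let $g_1,g_2,\ldots$ be independent with
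law $\nu$.
The tuple $g=(g_1,\ldots,g_k)$ need not generate $G_\ell$.
We show that it usually generates modulo most primes dividing $r$.

Fix $p|r$.
For a proper subgroup $H<G_p$, let $I(H)$ be the space of functions in $\PP_{\F_p}$
that vanish on $H$.
It is nonzero by Lemma \ref{lm_deg}.
Let $H'$ be its stabilizer under left translations.
The functions in $I(H)$ vanish on $H'$, so $H'$ is a proper subgroup.
If $x\notin H'$, then $I(\langle H,x\rangle)$ is strictly smaller than $I(H)$, since
it is invariant under $x$.
Thus, until the $g_i$ generate $G_p$, each new element lowers the dimension of this
space with conditional probability at least $2/5$.
The expected number of elements needed to generate $G_p$ is therefore at most $5N/2$.
So $g$ fails to generate $G_p$ with probability at most $5N/2k\le\eta/2$.

Apply Markov's inequality to the sum of $\log p$ over the primes $p|r$ at which $g$
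fails to generate.
With probability at least $1/2$, the product of these primes is at most $\ell^\eta$.
Suppose that this happens, and move these primes from $r$ to $u$.
We get $\ell=r'u'$ with $r'$ good, $\gcd(r',u')=1$ and $u'\le\ell^{2\eta}$, and $g$
generates $G_p$ for all $p|r'$.
By Proposition \ref{pr_flat}, there is $n\ll\log\ell$ with
\[
\|\sigma_g^{(n)}\|_2^2\le\|\pi_{r'}[\sigma_g^{(n)}]\|_2^2\le|G_{r'}|^{-1+2\eta}.
\]

The representation $\rho$ is a tensor product over the primes dividing $\ell$, and all
factors are nontrivial.
For $p|r'$, the factor is a representation of $G_p$, so its dimension is at least
$(p-1)/2\ge\sqrt p$.
Thus $\dim\rho\ge\sqrt{r'}\ge\ell^{3/8}$.
By the Plancherel formula,
\[
\ell^{3/8}\|\rho(\sigma_g)\|^{2n}\le\dim\rho\cdot\Tr\,\rho(\sigma_g)^{2n}
\le|G_\ell|\,\|\sigma_g^{(n)}\|_2^2\le|G_{u'}||G_{r'}|^{2\eta}
\le\ell^{4\eta d^2}=\ell^{1/8}.
\]
As $n\ll\log\ell$, we conclude that $\|\rho(\sigma_g)\|\le1-c$.
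Hence each unit vector $v$ satisfies
\[
\sum_{i\le k}\|\rho(g_i)v-v\|^2=(2k+1)\EE_{\sigma_g}(v)\ge c .
\]
This holds with probability at least $1/2$.
Taking expectations and using Lemma \ref{lm_heat}, we obtain
\[
c/2\le2k\,\EE_\nu(v)\le2k\,\beta(\mu)^{-1}\EE_\mu(v).
\]
Since $k$ depends only on $d$, the proposition is proved. \qed

\end{document}
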